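# Beating almost every tour: tight domination and below-average algorithms for the asymmetric TSP

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm for the asymmetric travelling salesman problem with arbitrary weights. Given $n$ cities and an integer $k\ge1$, it runs in time $2^{O(k)}$ times a polynomial. At most a fraction $(k/n)^k$ of all tours are cheaper than the tour it returns. For integer weights, that tour is also either optimal or at least $k$ below the average.

The first guarantee gives polynomial-time algorithms with domination ratio $1-n^{-C\log n}$ for every constant $C$. The best previous deterministic ratio for arbitrary weights was $1/2-o(1)$. The second guarantee shows that the asymmetric TSP below average is fixed-parameter tractable, which answers a question of Gutin and Patel. Both results are optimal under the Exponential Time Hypothesis, up to constants in the exponents. We also give a kernel with $O(k^2)$ vertices. One step of the construction resembles the bucketing method of Gutin, Kim, Mnich and Yeo for linear orders.

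## 1. Introduction

Let $V$ be a set of $n\ge3$ vertices, let $E$ be the set of all arcs $uv$ with $u\ne v$, and let $w:E\to\mathbb Q$. A *tour* is a directed Hamilton cycle. We assume neither symmetry nor the triangle inequality. Throughout, $R$ is a uniformly random tour and logarithms have base 2. Put

$$\operatorname{avg}(w)=\mathbb E\,w(R)=\frac{w(E)}{n-1},\qquad \beta(T)=\Pr[w(R)<w(T)].$$

An algorithm has *domination ratio* at least $1-\varepsilon(n)$ if its output $T$ satisfies $\beta(T)\le\varepsilon(n)$ on every instance.

The problem **ATSP Below Average** asks, for integer weights and a parameter $k\ge1$, whether some tour has weight at most $\operatorname{avg}(w)-k$.

### Previous results

**Domination.** Glover and Punnen [6] introduced domination analysis. They conjectured that no polynomial-time algorithm has ratio $1/\mathrm{poly}(n)$ unless P = NP. Gutin and Yeo [11] obtained ratio $1/(n-1)$. Bounds of this kind had also been found by Rublineckii and Sarvanov; see [15].

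Alon, Gutin and Krivelevich [1] asked for a constant ratio. Kühn and Osthus [14] obtained $1/2-o(1)$ by combining a reduction of Gutin and Yeo [10] with the Hamilton decomposition theorem behind their proof of Kelly's conjecture. To our knowledge this is the best previous deterministic result for arbitrary weights, even symmetric ones.

For symmetric weights in $\{0,1\}$, Kühn, Osthus and Patel [15] obtained $1-6n^{-1/28}$. They also showed that the Exponential Time Hypothesis (ETH) excludes ratio $1-\exp(-(\log n)^C)$ for some constant $C$. This left open whether $1-o(1)$ is attainable for general weights, and what the optimal rate is. Taking the best of polynomially many random tours gives only an inverse-polynomial error.

**Below average.** Gutin and Patel [9] proved that the symmetric problem is fixed-parameter tractable, with dependence $(O(k^3))!$ on the parameter. They asked whether the asymmetric problem is fixed-parameter tractable [9, Problem 7.1]. The question is Open Problem 8 in the survey of Gutin and Mnich [8], and is mentioned again in the 2026 paper [13].

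### New results

Write $|I|$ for the input length.

**Theorem 1.** There is a deterministic algorithm that, given $w$ and an integer $k\ge1$, finds in time $2^{O(k)}|I|^{O(1)}$ a tour $T$ with the following properties.

**(a)** $\beta(T)\le(k/n)^k$.

**(b)** If $w$ is integer-valued, then $T$ is optimal or $w(T)\le\operatorname{avg}(w)-k$.

The theorem covers the symmetric TSP, since each undirected Hamilton cycle corresponds to two tours of equal weight.

**Corollary 2.** For every constant $C>0$, the ATSP has a deterministic polynomial-time algorithm with domination ratio at least $1-n^{-C\log n}$. ATSP Below Average can be solved in time $2^{O(k)}|I|^{O(1)}$.

*Proof.* For the first claim, take $k=\lceil2C\log n\rceil$. For large $n$ we have $k\le\sqrt n$, so $(k/n)^k\le n^{-C\log n}$. Instances with bounded $n$ are solved exactly. For the second claim, part (b) shows that it suffices to test whether $w(T)\le\operatorname{avg}(w)-k$. ∎

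**Theorem 3.** Assume ETH. The following hold even for symmetric weights in $\{0,1\}$.

1. If $g(n)\to\infty$, no polynomial-time algorithm has domination ratio at least $1-n^{-g(n)\log n}$.
2. Guarantee (a) cannot be achieved in time $2^{o(k)}|I|^{O(1)}$.
3. ATSP Below Average cannot be solved in time $2^{o(k)}|I|^{O(1)}$.

Thus, under ETH, the threshold for polynomial-time domination is $1-\exp(-\Theta(\log^2n))$.

**Theorem 4.** In polynomial time, an instance of ATSP Below Average can be solved or reduced to an equivalent instance with $O(k^2)$ vertices, $O(k^2)$ arcs of nonzero weight, weights of absolute value $O(k^2)$, and parameter at most $2k$.

### Method

Gutin, Kim, Mnich and Yeo [7] solved Betweenness above average as follows. They first remove a part of the objective that is the same for all solutions. They then assign the elements independently to a constant number of buckets, and average over the solutions compatible with that assignment. This replaces a random permutation by independent labels, which can be controlled through moments of bounded order.

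Our Lemmas 5 and 7 resemble these steps, and Lemma 7 uses their encoding of labels by signs. Our argument differs in two main ways.

First, in [7] the gain over the average comes from the variance, through a fourth-moment inequality. Tour weights satisfy no such inequality: if only one arc has nonzero weight, the fourth central moment is of order $n$ times the squared variance. We instead use the reduction step to move all negative weight onto a regular digraph $G$ of degree $D\ll n$. Our compatible solutions follow arcs of $G$ from each bucket to the next. They use an arc of $G$ with probability about $1/D$, whereas a uniform tour uses it with probability about $1/n$. The moment inequality serves to show that the buckets are balanced.

Second, to compare our tour with a very small family of competitors, we condition on $O(k)$ arcs so that no other arc is much more likely than usual. This is the spreadness argument used in [4, 16].

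Random vertex labels are also used to obtain path systems in Alon's approach to linear arboricity [2]. Vertex potentials, and the dichotomy between a large matching and a small vertex cover, are used for the symmetric problem in [9]. We make no attempt to optimize constants.

## 2. Notation and normal form

A *forest* is a set of arcs forming vertex-disjoint directed paths. We write $V(F)$ for the vertices incident with its arcs. When counting the paths of a forest, we regard every other vertex as a one-vertex path. A forest with $j$ arcs lies in exactly $(n-1-j)!$ tours.

Functions on arcs or vertices are extended to sets by summation. For an arc set $H$ and a vertex set $W$, let $H-W$ consist of the arcs of $H$ with no end in $W$.

Let $y=\lfloor(n/k)^{1/5}\rfloor$, and let $y_0$ be a sufficiently large absolute constant. If $y<y_0$, then $n=O(k)$, and the Bellman–Held–Karp algorithm finds an optimal tour in the time allowed by Theorem 1. In Sections 2–5 we therefore assume $y\ge y_0$. Set

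$$L=ky,\qquad D=ky^2,\qquad \ell=2^{14},\qquad \eta=23/\ell.$$

We have

$$ky^5\le n\le ky^6.\tag{1}$$

Whenever an inequality needs $y$ to be large, the required lower bound is independent of $n$, $k$ and $w$.

**Lemma 5 (reduction rule).** In polynomial time we can find numbers $a_v,b_v$ for $v\in V$, and a set $G\subseteq E$ with all in-degrees and out-degrees equal to $D$, such that $w(uv)-a_u-b_v$ is nonpositive on $G$ and nonnegative outside $G$. If $w$ is integral, so are $a$ and $b$.

*Proof.* Minimize $\sum_e w(e)x_e$ subject to $0\le x_e\le1$ and to all in-sums and out-sums of $x$ being $D$. This is a bipartite minimum-cost flow problem, and $x_e=D/(n-1)$ is feasible. In polynomial time we obtain an integral optimal flow and optimal potentials $a,b$. The potentials can be taken integral when the costs are integral. Let $G=\{e:x_e=1\}$. The sign conditions are complementary slackness. ∎

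Subtracting $a_u+b_v$ from each $w(uv)$ changes all tour weights by the same amount. We may therefore assume that

$$w=c-p,\qquad c,p\ge0,\qquad c=0\text{ on }G,\qquad p=0\text{ outside }G.$$

We call $c$ the *cost* and $p$ the *profit*.

Let $\theta$ be the $(Ln)$-th largest value of $c$ on $E$, counted with multiplicity. Call an arc *heavy* if its cost exceeds $\theta$. There are fewer than $Ln$ heavy arcs. Define

$$\bar c(e)=\min\{c(e),\theta\},\qquad \mu=\bar c(E)/n.$$

Then

$$\mu\ge L\theta,\qquad\text{and}\qquad \mu=0\ \text{ if }\ \theta=0.\tag{2}$$

**Lemma 6.** $\Pr[c(R)<\mu/2]\le2n\,e^{-L/20}$.

*Proof.* This is trivial if $\theta=0$. Otherwise we use an inequality of Chatterjee [5, Proposition 1.1]. If $\alpha_{uv}\in[0,1]$, $\pi$ is a uniform permutation, and $Y=\sum_u\alpha_{u\pi(u)}$, then

$$\Pr[|Y-\mathbb EY|\ge t]\le2\exp\left(-\frac{t^2}{4\mathbb EY+2t}\right).$$

Take $\alpha_{uv}=\bar c(uv)/\theta$ and $\alpha_{uu}=0$. Then $\mathbb EY=\mu/\theta\ge L$. With $t=\mathbb EY/2$, the bound is at most $2e^{-L/20}$. The permutation $\pi$ is a tour with probability $1/n$. Conditioning on this event and using $c\ge\bar c$ proves the lemma. ∎

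## 3. The bucket lemma

We construct a distribution on forests that uses every arc of $G$ with probability nearly $1/D$. The first twenty buckets are kept as a reservoir for joining the paths later.

**Lemma 7.** Let $\mathcal S$ be a family of at most $n$ subsets of $V$, each of size at least $0.89n$. In polynomial time we can construct a nonempty list of pairs $(U,P)$, where $U\subseteq V$ and $P\subseteq G-U$ is a forest, with the following properties.

1. Every pair has $|U|\le20.1\,n/\ell$, and $|U\cap S|\ge17.7\,n/\ell$ for all $S\in\mathcal S$.
2. In every pair, $P$ partitions $V\setminus U$ into at most $4n/\ell$ paths.
3. For a uniformly random pair from the list, $\Pr[e\in P]\ge(1-\eta)/D$ for every $e\in G$.

*Proof.* **Choosing the buckets.** Let $\phi:V\to\{1,\dots,\ell\}$ have uniform, 10-wise independent values. A sample space of size at most $(2n)^{10}$ suffices. Indeed, embed $V$ in the smallest field of characteristic 2 with at least $n$ elements, evaluate a random polynomial of degree at most 9, and keep 14 bits of each value. Write $V_i=\phi^{-1}(i)$.

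The *test sets* are $V$, the members of $\mathcal S$, and all in-neighbourhoods and out-neighbourhoods of $G$. There are at most $3n+1$ of them, and each has size at least $D$. Call $\phi$ *balanced* if

$$\left||S\cap V_i|-\frac{|S|}{\ell}\right|\le\frac{|S|}{\ell^2}\tag{3}$$

for every test set $S$ and every $i$.

Condition on any values of the labels of two distinct vertices $u,v$. The other labels remain uniform and 8-wise independent. For a test set $S$ and a label $i$, put

$$Y=\sum_{z\in S\setminus\{u,v\}}\left(\mathbf 1[\phi(z)=i]-\frac1\ell\right).$$

The eighth moment of $Y$ is the same as under full independence. As in [7], encode each label by independent signs, here 14 of them. Then $Y$ is a polynomial of degree at most 14 in these signs.

The hypercontractive inequality [18, Theorem 9.21] states that $\mathbb Ef^8\le7^{4d}(\mathbb Ef^2)^4$ for every polynomial $f$ of degree at most $d$ in independent uniform signs. Hence $\mathbb EY^8=O(|S|^4)$.

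A violation of (3) forces $|Y|\ge|S|/\ell^2-2\ge|S|/(2\ell^2)$. By Markov's inequality, this has probability $O(D^{-4})$. By a union bound and (1), the conditional probability that $\phi$ is unbalanced is $O(n/D^4)=O(y^{-2})$, which is at most $1/\ell$. Consequently, for all $u\ne v$ and all $i,j$,

$$\Pr[\phi(u)=i,\ \phi(v)=j\mid\phi\text{ balanced}]\ge\frac{1-1/\ell}{\ell^2}.\tag{4}$$

**Choosing a compatible forest.** For balanced $\phi$, set $U=V_1\cup\dots\cup V_{20}$. Property 1 follows from (3).

Let $G_\phi$ consist of the arcs of $G$ from $V_i$ to $V_{i+1}$, for $21\le i\le\ell-1$. This digraph is acyclic. By (3), its in-degrees and out-degrees are at most

$$\Delta=\lfloor(1+1/\ell)D/\ell\rfloor.$$

View $G_\phi$ as a bipartite graph between tails and heads. By König's edge-colouring theorem, we can partition it into $\Delta$ matchings in polynomial time.

We can also make the sizes of these matchings differ by at most one. If two sizes differ by at least two, the union of those two matchings has a path component with one more edge from the larger. Swapping colours on this path decreases the sum of the squared sizes, so polynomially many swaps suffice.

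Since $G_\phi$ is acyclic, each matching is a forest $P$. For each balanced point of the sample space, put all $\Delta$ pairs $(U,P)$ on the list.

Every vertex outside $U\cup V_\ell$ has out-degree at least $(1-1/\ell)D/\ell\ge(1-2/\ell)\Delta$ in $G_\phi$. Thus each forest has

$$|P|\ge(1-2/\ell)(n-|U|-|V_\ell|)-1.$$

Its number of paths in $V\setminus U$ is

$$n-|U|-|P|\le|V_\ell|+2n/\ell+1\le4n/\ell.$$

This proves property 2. Finally, (4) gives, for every $e\in G$,

$$\Pr[e\in P]\ge\frac{(\ell-21)(1-1/\ell)}{\ell^2\Delta}
\ge\frac{(1-21/\ell)(1-1/\ell)}{(1+1/\ell)D}
\ge\frac{1-23/\ell}{D}.\qquad∎$$

## 4. Completing a small forest

The next proposition produces a tour that keeps the profit of a prescribed small forest. It also collects a $1/(2D)$ share of the profit outside a small vertex set, and its cost contributes only $\mu/4$ to the bound.

**Proposition 8.** Given a forest $F\subseteq G$ with $|F|\le8k$, we can find in polynomial time a set $W\subseteq V$ with $|W|\le121L$ and a tour $T$ such that

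$$w(T)\le\frac\mu4-p(F)-\frac{p(G-W)}{2D}.\tag{5}$$

*Proof.* **Step 1: good pairs.** Define

$$\gamma(u,v)=\bar c(uv)+\bar c(vu),\qquad \sigma(v)=\frac1n\sum_{u\ne v}\gamma(u,v).$$

Then $\sigma(V)=2\mu$, and $\sigma(v)\le2\theta\le2\mu/L$ for every $v$.

Call a pair of distinct vertices $u,v$ *good* if neither $uv$ nor $vu$ is heavy and $\gamma(u,v)\le20(\sigma(u)+\sigma(v))$. For a good pair,

$$c(uv),\ c(vu)\le20(\sigma(u)+\sigma(v)).\tag{6}$$

Let $X$ be the set of vertices incident with more than $n/20$ heavy arcs. Since there are fewer than $Ln$ heavy arcs, $|X|\le40L$.

For any $v$, at most $n/20$ vertices $u$ have $\gamma(u,v)>20\sigma(v)$. So for $v\notin X$, the set $S_v$ of vertices forming a good pair with $v$ satisfies

$$|S_v|\ge n-1-n/10\ge0.89n.$$

**Step 2: making the vertices of $X$ internal.** We extend $F$ until every $x\in X$ has an incoming and an outgoing arc. For each missing arc, add an arc of $G$, in the required direction, between $x$ and a vertex $z$ such that:

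- $z\notin X\cup V(F)$, and $z$ has not been chosen before;
- $\sigma(z)\le4\mu/D$.

There are $D$ candidates for $z$. The first condition excludes at most $16k+3|X|\le121L<D/2$ of them. The second excludes at most $D/2$, because $\sigma(V)=2\mu$. A choice therefore always exists.

Each added arc has a previously isolated end, so the result is a forest $F'\subseteq G$. Let $W=V(F')$. Then $X\subseteq W$ and $|W|\le121L$.

Every vertex of $W$ that is an end of a path of $F'$ either lies in $V(F)$ or is one of the at most $80L$ chosen vertices. The total $\sigma$-value of these ends is at most

$$16k\cdot\frac{2\mu}{L}+80L\cdot\frac{4\mu}{D}=\frac{352\mu}{y}.\tag{7}$$

**Step 3: joining the paths.** Apply Lemma 7 to $\mathcal S=\{S_v:v\notin X\}$. For each listed pair $(U,P)$, form the forest

$$Q=F'\cup(P-W)\subseteq G.$$

Let $Z$ be the set of ends of its paths, including one-vertex paths. By Step 2, $Z\cap X=\varnothing$. Every vertex of $U\setminus W$ is a one-vertex path of $Q$.

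Deleting a vertex from a forest increases its number of paths by at most one, and $F'$ has at most $|W|$ paths within $W$. So the number of paths of $Q$ is at most

$$|U|+4n/\ell+2|W|\le25n/\ell.$$

Form an undirected graph whose nodes are these paths. Two paths are adjacent if every end of one forms a good pair with every end of the other.

A path with ends $u,v$, possibly equal, is adjacent to every one-vertex path in $(U\cap S_u\cap S_v)\setminus W$. Its degree is therefore at least

$$(2\cdot17.7-20.1)\,n/\ell-|W|\ge15n/\ell.$$

This exceeds half the number of nodes. By Dirac's theorem the graph has a Hamilton cycle, and the usual rotation proof finds one in polynomial time.

Follow this cycle, joining the last vertex of each path to the first vertex of the next. We obtain a tour $T_{U,P}\supseteq Q$.

The arcs of $Q$ have cost zero. Each joining arc has ends that form a good pair in $Z$, and each vertex meets at most two joining arcs. By (6),

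$$c(T_{U,P})\le40\,\sigma(Z).\tag{8}$$

**Step 4: averaging.** Choose $(U,P)$ uniformly from the list, and fix $v\notin W$. At least $D-|W|$ arcs of $G-W$ leave $v$. The events that these arcs belong to $P$ are mutually exclusive. By property 3 of Lemma 7, the probability that $v$ has no outgoing arc in $Q$ is at most

$$1-(1-\eta)(1-|W|/D)\le\eta+121/y.$$

The same bound holds for incoming arcs. Together with (7), this gives

$$\mathbb E\,\sigma(Z)\le2(\eta+121/y)\cdot2\mu+352\mu/y=(4\eta+836/y)\mu.$$

Since $160\eta<0.23$ and $y$ is large, (8) yields $\mathbb E\,c(T_{U,P})\le\mu/4$.

Profits are nonnegative, so property 3 also gives

$$\mathbb E\,p(T_{U,P})\ge p(F)+\mathbb E\,p(P-W)\ge p(F)+\frac{p(G-W)}{2D}.$$

A tour of least weight among the polynomially many tours $T_{U,P}$ therefore satisfies (5). ∎

## 5. Proof of Theorem 1

### The algorithm

1. Apply the reduction rule of Lemma 5.
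2. Find a forest $F$ of maximum profit among all forests with at most $8k$ arcs. Delete its arcs of profit zero, so that $F\subseteq G$.
3. Apply Proposition 8 to $F$, obtaining $W$ and $T$. Output $T$.

Steps 1 and 3 take polynomial time. Step 2 uses colour coding [3]. In time $2^{O(k)}n^{O(1)}$ one can deterministically construct a family of maps $V\to\{1,\dots,16k\}$ such that every set of at most $16k$ vertices is mapped injectively by some member [3, 17].

For each map, run a dynamic program over sequences of distinctly coloured vertices. Each new vertex either starts a new path or receives an arc from the previous vertex. A state records the set of colours used, the last vertex and the number of arcs, and stores the greatest attainable profit. This finds $F$ in time $2^{O(k)}|I|^{O(1)}$.

### An exchange inequality

For a forest $F_0$, let $\operatorname{Ext}(F_0)$ be the set of arcs $e\notin F_0$ such that $F_0\cup\{e\}$ is a forest. The next lemma uses the optimality of $F$ to pay for the profit at $W$ that (5) omits.

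**Lemma 9.** Every forest $F_0$ with $|F_0|\le7k$ satisfies

$$p(F_0)+\frac{2y}{n}\,p(\operatorname{Ext}(F_0))\le\frac{p(F_0)+p(F)}2+\frac{p(G-W)}{2D}.$$

*Proof.* Let $H$ consist of the arcs of $G\cap\operatorname{Ext}(F_0)$ that meet $W$. Then $|H|\le2D|W|\le242DL$.

Each arc of $H$ goes from the last vertex of a path of $F_0$ to the first vertex of a different path. Contract every path of $F_0$ to a single node and ignore directions. Then $H$ becomes a loopless multigraph of maximum degree at most $2D$. Greedy edge-colouring partitions it into at most $4D$ matchings.

Split each matching into as few pieces of size at most $k$ as possible. The total number of pieces is at most

$$4D+|H|/k\le243ky^3.$$

For each piece $J$, the set $F_0\cup J$ is a forest with at most $8k$ arcs. Hence $p(J)\le p(F)-p(F_0)$. This difference is nonnegative by the choice of $F$. Using (1),

$$\frac{2y}{n}\,p(H)\le\frac{486ky^4}{n}\bigl(p(F)-p(F_0)\bigr)\le\frac{p(F)-p(F_0)}2.$$

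Finally, $p(\operatorname{Ext}(F_0))\le p(H)+p(G-W)$ and $2y/n\le1/(2D)$. ∎

### Proof of (a)

Suppose that $\beta(T)>(k/n)^k$. By (1), $\beta(T)>y^{-6k}$. Let $A$ be the event that

$$w(R)<w(T)\qquad\text{and}\qquad c(R)\ge\mu/2.$$

For large $y$,

$$2n\,e^{-L/20}\le2ky^6e^{-ky/20}\le(2y^6e^{-y/20})^k\le y^{-7k}.$$

Lemma 6 therefore gives $\Pr[A]\ge y^{-6k}-y^{-7k}\ge y^{-7k}$.

Among all forests, choose $F_0$ to maximize

$$y^{-|F_0|}\Pr[A\mid F_0\subseteq R].$$

The empty forest gives a value of at least $y^{-7k}$, so $|F_0|\le7k$.

Let $e\in\operatorname{Ext}(F_0)$. Counting tours gives

$$\Pr[e\in R\mid F_0\subseteq R]=\frac1{n-1-|F_0|}\le\frac2n.$$

By Bayes' rule and the choice of $F_0$,

$$\Pr[e\in R\mid A,\ F_0\subseteq R]
=\frac{\Pr[A\mid F_0\cup\{e\}\subseteq R]}{\Pr[A\mid F_0\subseteq R]}\cdot\Pr[e\in R\mid F_0\subseteq R]
\le\frac{2y}{n}.$$

If $F_0\subseteq R$, then every arc of $R\setminus F_0$ belongs to $\operatorname{Ext}(F_0)$, because $|F_0|+1<n$. Lemma 9 and the inequality $p(F_0)\le p(F)$ now give

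$$\mathbb E[p(R)\mid A,\ F_0\subseteq R]\le p(F)+\frac{p(G-W)}{2D}.$$

On $A$ we have $c(R)\ge\mu/2$. Hence, by (5),

$$\mathbb E[w(R)\mid A,\ F_0\subseteq R]\ge\frac\mu2-p(F)-\frac{p(G-W)}{2D}\ge w(T).$$

But $w(R)<w(T)$ everywhere on $A$. This contradiction proves (a).

### Proof of (b)

Apply Lemma 9 with $F_0=\varnothing$. Since $\operatorname{Ext}(\varnothing)=E$ and $1/(n-1)\le2y/n$,

$$\operatorname{avg}(w)=\frac{c(E)-p(E)}{n-1}\ge\mu-\frac{p(F)}2-\frac{p(G-W)}{2D}.$$

Together with (5), this gives

$$\operatorname{avg}(w)-w(T)\ge\frac{3\mu}{4}+\frac{p(F)}2.\tag{9}$$

Suppose the weights are integers. If $\theta>0$, then $\theta\ge1$, so $\mu\ge ky$ by (2), and the right side of (9) is at least $k$. It is also at least $k$ if $p(F)\ge2k$.

In the remaining case, $\mu=0$ and $p(F)<2k$. No tour contains $2k$ arcs of positive profit, since these would form a forest of profit at least $2k$. Thus the positive-profit arcs of any tour $T'$ form a forest with fewer than $2k$ arcs, and $p(T')\le p(F)$. By (5),

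$$w(T')\ge-p(T')\ge-p(F)\ge w(T).$$

So $T$ is optimal. This completes the proof of Theorem 1. ∎

## 6. Lower bounds: proof of Theorem 3

ETH implies that, for some $\delta>0$, Hamilton Path on undirected graphs with $h$ vertices cannot be solved in time $O(2^{\delta h})$. This follows from [12] and the standard linear-size reductions. We use a padding argument, sharpening the bound of [15].

Let $H$ be a graph on $h\ge3$ vertices. Add isolated vertices to reach $n>h$ vertices. Give weight 0 to both orientations of each edge of $H$, and weight 1 to every other arc. Every tour has weight at least $n-h+1$, with equality exactly when it contains a Hamilton path of $H$.

If $H$ has a Hamilton path, then the fraction of tours of weight $n-h+1$ is at least

$$\frac{(n-h)!}{(n-1)!}>n^{-h}.$$

Thus any tour $T$ with $\beta(T)\le n^{-h}$ decides whether $H$ has a Hamilton path.

1. Fix $\varepsilon>0$ and take $n=\lceil2^{\varepsilon h}\rceil$. For large $h$ we have $n>h$ and $g(n)\log n\ge h$. The proposed algorithm would solve Hamilton Path in time $n^{O(1)}=2^{O(\varepsilon h)}$. The implied constant does not depend on $\varepsilon$, so a small enough $\varepsilon$ contradicts ETH.

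2. Take $k=2h$ and $n=4h^2$. Then $(k/n)^k=n^{-h}$, so the proposed algorithm would solve Hamilton Path in time $2^{o(h)}$.

3. Take $n=h^2$. Then $\operatorname{avg}(w)=n-2|E(H)|/(n-1)$ lies in $(n-1,n]$. Put $k=\lfloor\operatorname{avg}(w)\rfloor-(n-h+1)$, which is $h-2$ or $h-1$. The resulting instance is a yes-instance exactly when $H$ has a Hamilton path. Again we would obtain running time $2^{o(h)}$. ∎

## 7. The kernel: proof of Theorem 4

**Case 1: $y<y_0$.** Here $n=O(k)$, so only the weights need to be reduced.

By orthogonal projection, find rational $a_v,b_v$ such that $w_0(uv)=w(uv)-a_u-b_v$ has all in-sums and out-sums equal to zero. Then $\operatorname{avg}(w_0)=0$. For an arc $uv$ minimizing $w_0$,

$$\mathbb E[w_0(R)\mid uv\in R]=w_0(uv)+\frac{w_0(uv)-w_0(vu)}{n-2}\le w_0(uv).$$

If $w_0(uv)\le-k$, answer yes. Otherwise all values of $w_0$ exceed $-k$, and the zero sums imply $|w_0(e)|\le nk$ for every $e$. The integer weights $w(uv)-\lfloor a_u\rfloor-\lfloor b_v\rfloor$ then give an equivalent instance. Their absolute values are at most $nk+2=O(k^2)$.

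**Case 2: $y\ge y_0$.** Apply Lemma 5. Call an arc *positive* if it has positive profit, and find a maximal set $M$ of vertex-disjoint positive arcs. The forest $F$ and tour $T$ of Section 5 will be used only in the analysis.

If $\theta>0$, or $|M|\ge2k$, or some arc has profit at least $2k$, then (9) shows that the answer is yes.

Otherwise $\mu=0$, and the set $K=V(M)$ has fewer than $4k$ vertices and meets every positive arc. Every forest or tour therefore has fewer than $8k<n$ positive arcs. Let $p^*$ be the maximum profit of any forest. Then $p(F)=p^*$, and every tour has weight at least $-p^*$. By (5), the optimum is exactly $-p^*$.

By (9), $p^*\ge2k$ implies that the answer is yes. Hence the answer is yes exactly when

$$p^*\ge t,\qquad\text{where } t=\min\{2k,\lceil k-\operatorname{avg}(w)\rceil\}.$$

Keep all positive arcs inside $K$. For each $v\in K$, also keep the $16k$ most profitable positive arcs from $v$ to $V\setminus K$, and the $16k$ most profitable positive arcs from $V\setminus K$ to $v$. If there are fewer, keep them all. This leaves $O(k^2)$ arcs, each of profit less than $2k$.

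The maximum profit of a forest is unchanged. Indeed, a forest of positive arcs meets fewer than $16k$ vertices. Any discarded arc in it can therefore be replaced by a kept arc at the same vertex of $K$, in the same direction, whose other end is unused. This does not decrease the profit.

Define a new instance on the ends of the kept arcs together with three new vertices. Let $w^*=-p$ on the kept arcs and $w^*=0$ elsewhere. The kept arcs in any tour form a forest, and every forest extends to a tour. So the optimum of the new instance is $-p^*$.

Set $k^*=\lfloor\operatorname{avg}(w^*)\rfloor+t\le2k$. By integrality,

$$-p^*\le\operatorname{avg}(w^*)-k^*\iff p^*\ge t.$$

If $k^*\le0$, answer yes. Otherwise output $(w^*,k^*)$. ∎

## References

1. N. Alon, G. Gutin and M. Krivelevich, Algorithms with large domination ratio, *J. Algorithms* 50 (2004).
2. N. Alon and J. Spencer, *The Probabilistic Method*, Wiley, Chapter 5, section on linear arboricity.
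3. N. Alon, R. Yuster and U. Zwick, Color-coding, *J. ACM* 42 (1995).
4. R. Alweiss, S. Lovett, K. Wu and J. Zhang, Improved bounds for the sunflower lemma, *Ann. of Math.* 194 (2021).
5. S. Chatterjee, Stein's method for concentration inequalities, *Probab. Theory Related Fields* 138 (2007); arXiv:math/0604352.
6. F. Glover and A. Punnen, The travelling salesman problem: new solvable cases and linkages with the development of approximation algorithms, *J. Oper. Res. Soc.* 48 (1997).
7. G. Gutin, E. J. Kim, M. Mnich and A. Yeo, Betweenness parameterized above tight lower bound, *J. Comput. System Sci.* 76 (2010).
8. G. Gutin and M. Mnich, A survey on graph problems parameterized above and below guaranteed values, arXiv:2207.12278.
9. G. Gutin and V. Patel, Parameterized traveling salesman problem: beating the average, *SIAM J. Discrete Math.* 30 (2016); arXiv:1408.0531.
10. G. Gutin and A. Yeo, TSP tour domination and Hamilton cycle decompositions of regular digraphs, *Oper. Res. Lett.* 28 (2001).
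11. G. Gutin and A. Yeo, Polynomial approximation algorithms for the TSP and the QAP with a factorial domination number, *Discrete Appl. Math.* 119 (2002).
12. R. Impagliazzo, R. Paturi and F. Zane, Which problems have strongly exponential complexity?, *J. Comput. System Sci.* 63 (2001).
13. S. Khargeliia and D. Sagunov, Exploiting spanning trees for directed acyclicity, arXiv:2607.07705.
14. D. Kühn and D. Osthus, Hamilton decompositions of regular expanders: a proof of Kelly's conjecture for large tournaments, *Adv. Math.* 237 (2013); arXiv:1202.6219.
15. D. Kühn, D. Osthus and V. Patel, A domination algorithm for $\{0,1\}$-instances of the travelling salesman problem, *Random Structures Algorithms* 48 (2016); arXiv:1401.4931.
16. A. Kupavskii and D. Zakharov, Spread approximations for forbidden intersections problems, *Adv. Math.* 445 (2024).
17. M. Naor, L. Schulman and A. Srinivasan, Splitters and near-optimal derandomization, *FOCS* 1995.
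18. R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.
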